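\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ab}[1]{\langle #1\rangle}
\newcommand{\nc}{\mathsf{NC}}
\newcommand{\qnc}{\textsf{quasi-NC}}

\begin{document}

\title{A Short Proof that General Matching is in Quasi-NC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Svensson and Tarnawski [2017] that the Isolation Lemma for perfect matchings in general graphs has a quasi-polynomial derandomization. The proof also improves the bounds. The number of weight functions and the size of the weights both drop from $n^{O(\log^2 n)}$ to $n^{O(\log n)}$, which is what Fenner, Gurjar and Thierauf [2016] obtained for bipartite graphs.

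The idea is to cut alternating cycles along a binary tree that refines a laminar family of tight odd sets. The resulting pieces have only polynomially many different weights, and each piece consists of five pieces of half the size. A single induction on size then suffices.
\end{abstract}

\section{Introduction}

Whether a perfect matching can be found by a fast deterministic parallel algorithm is one of the classical questions of derandomization. With random bits, polylogarithmic time and polynomially many processors are enough, both to decide existence~\cite{Lov79} and to find a matching~\cite{KUW86,MVV87}.

The algorithm of Mulmuley, Vazirani and Vazirani~\cite{MVV87} needs randomness for one purpose. It requires edge weights that are \emph{isolating}, meaning that exactly one perfect matching has minimum weight, and their Isolation Lemma says that small random weights are likely to be so. Any explicit family of weight functions that always contains an isolating one therefore gives a deterministic algorithm.

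Fenner, Gurjar and Thierauf~\cite{FGT16} constructed such a family for bipartite graphs, with size and weights $n^{O(\log n)}$. Svensson and Tarnawski~\cite{ST17} handled all graphs, with size and weights $n^{O(\log^2 n)}$. Bipartite matching has recently been placed in $\nc$ by Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT26}, using an algebraic method based on subspace designs (see also~\cite{KS26}). For isolation in general graphs, we know of no earlier proof other than that of~\cite{ST17}.

We prove their main theorem in the following stronger form.

\begin{theorem}\label{thm:main}
Given $n$, one can construct in $\qnc$ a family of $n^{O(\log n)}$ weight functions on $\{1,\dots,\binom n2\}$, with nonnegative integer values at most $n^{O(\log n)}$, that contains an isolating function for every $n$-vertex graph with a perfect matching.
\end{theorem}

It follows that a perfect matching can be found in time $O(\log^2 n)$ on $n^{O(\log n)}$ processors (Section~\ref{sec:complexity}). The proof of Theorem~\ref{thm:main} takes for granted only Edmonds' description of the perfect matching polytope, linear programming duality and Bertrand's postulate.

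\subsection{The bipartite argument}

In~\cite{FGT16} the weight function is built in $\log n$ rounds, each of which breaks some of the ties left by the previous rounds. If the union of the optimal matchings has no cycle of length at most $\lambda$, then it has polynomially many cycles of length at most $2\lambda$. One more small weight function destroys all of these.

The counting step can be explained by duality. On the edges of optimal matchings we have $w(uv)=y_u+y_v$ for some vertex potentials $y$. The alternating sum of the weights along a path therefore telescopes, and depends only on the ends of the path. So if short paths have distinct alternating weights, there are few of them. Then there are also few paths of twice the length.

\subsection{The obstacle in general graphs}

In a general graph the dual solution has a variable $y_S$ for every set $S$ in a laminar family of odd sets. A path that leaves $S$ picks up $+y_S$ or $-y_S$, according to the parity of the step at which it leaves. A path may leave many nested sets, so its ends no longer determine its alternating weight.

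Svensson and Tarnawski overcome this by an induction with two interlocking parts. One part makes the matchings inside small odd sets unique, so that these sets can be contracted. It takes $\log n$ extra phases per round to deal with chains of sets. The other part counts and removes short closed walks in a node-weighted contracted multigraph, and has to lift such walks from one contraction to another. Gurjar, Thierauf and Vishnoi~\cite{GTV17} observed that a polynomial bound on the number of near-shortest vectors in the face lattices of the polytope would give another proof, with better parameters. We neither prove nor need such a bound.

\subsection{Our approach}

We keep the telescoping argument, but apply it only to paths for which it is valid.

Let a cycle $C$ be the symmetric difference of two optimal matchings. Each set of the laminar family that cuts $C$ meets it in a single arc with an odd number of vertices. We complete these arcs to a binary tree of arcs. An arc of the tree can be cut by a set $S$ only if it contains the whole arc of $S$. Since the latter is odd, the sign with which $y_S$ appears is forced. Thus \emph{the alternating weight of a tree arc is determined by its ends} (Lemma~\ref{lem:few}).

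The tree may be unbalanced, so we work with \emph{pieces}: tree arcs with at most one smaller tree arc removed. Pieces still have polynomially many weights, and a piece of size at most $2\lambda$ is a union of five pieces of size at most $\lambda$ (Lemma~\ref{lem:split}). Our only invariant is that distinct pieces of size at most $\lambda$ have distinct weights. It implies that there are polynomially many such pieces, and hence polynomially many of size at most $2\lambda$. One more weight function separates all of those. Nothing is contracted or lifted, no walks with repeated edges appear, and chains need no separate treatment.

\paragraph{Sources of the ideas.}
The doubling scheme and the concatenation of weight functions come from~\cite{FGT16}. From~\cite{ST17} we take the use of a maximal laminar family of tight sets that grows from round to round. Our pieces are analogues, on a single cycle, of the layers in their chain argument. Making small objects unique in order to bound the number of objects of twice the size is also how paths and circuit certificates are isolated in~\cite{KT16,MP17}. Lemma~\ref{lem:split} is the classical tree-balancing argument of~\cite{LSH65,Bre74}, and Lemmas~\ref{lem:dual} and~\ref{lem:hash} are standard. Alternating cycles are also organized into intervals, for a different purpose, in recent work on approximate counting~\cite{LM26}. What we believe to be new is Lemma~\ref{lem:few} and the use of pieces as the measure of progress.

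\subsection{Future work}

Each round adds $O(\log n)$ bits to the weights. Polynomially bounded weights would require later rounds to reuse the bits of earlier ones, and our argument gives no way of doing so.

\subsection{Outline}

Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:pieces} defines parsed cycles and their pieces. Section~\ref{sec:good} states the invariant and derives Theorem~\ref{thm:main} from a doubling step, which is proved in Section~\ref{sec:key}.

\section{Preliminaries}\label{sec:prelim}

Fix a graph $G=(V,E)$ on $n\ge2$ vertices that has a perfect matching. List all pairs of vertices as $e_1,\dots,e_m$, where $m=\binom n2$. A \emph{weight function} assigns an integer to each pair, and we view its restriction to $E$ as a vector in $\mathbb{Z}^E$. We write $\delta(S)$ for the set of edges with exactly one endpoint in $S$, and $\one_A$ for the indicator vector of $A$. Also, $[a,b]=\{a,\dots,b\}$ and $[k]=[1,k]$.

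\subsection{Parallel complexity}\label{sec:complexity}

The class $\qnc$ consists of the problems with polylogspace-uniform circuits of size $2^{\log^{O(1)}n}$ and polylogarithmic depth. The passage from Theorem~\ref{thm:main} to an algorithm is the same as in~\cite{FGT16,ST17}, and is not used in the rest of the paper.

Given $w$, form the skew-symmetric matrix with entries $\pm2^{w(e)}$ at the edges $e$ of $G$ and zeros elsewhere. If $w$ isolates $M$, the largest power of two dividing its determinant is $2^{2w(M)}$, and $M$ consists of the edges whose deletion changes this~\cite{MVV87}. These determinants have $N=n^{O(\log n)}$ bits. They can be computed modulo primes of $O(\log N)$ bits in depth $O(\log^2n)$~\cite{Ber84}, and recovered by Chinese remaindering in depth $O(\log N)$~\cite{BCH86}. We try all $w$ in the family in parallel and return the first output that is a perfect matching. The total size is $n^{O(\log n)}$ and the depth is $O(\log^2 n)$.

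\subsection{Tight sets and duality}

A perfect matching is \emph{$w$-optimal} if it has minimum $w$-weight. Let $E_w$ be the union of the $w$-optimal matchings. A set $S\subseteq V$ of odd size is \emph{$w$-tight} if every $w$-optimal matching has exactly one edge in $\delta(S)$. Two sets \emph{cross} if they intersect and neither contains the other. A family is \emph{laminar} if no two of its members cross.

\begin{definition}
We call $(w,\cL)$ a \emph{weight-laminar pair} if $w$ is a weight function and $\cL$ is an inclusion-wise maximal laminar family of $w$-tight sets.
\end{definition}

Singletons are tight and cross nothing, so $\cL$ contains all of them. The next lemma is a standard consequence of uncrossing (see~\cite{ELP82,LRS11,ST17}). Appendix~\ref{app:dual} contains a full proof.

\begin{lemma}\label{lem:dual}
For every weight-laminar pair $(w,\cL)$ there are real numbers $(y_S)_{S\in\cL}$ such that
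\[
w(e)=\sum_{S\in\cL:\ e\in\delta(S)}y_S\qquad\text{for all }e\in E_w.
\]
\end{lemma}

\subsection{Weight functions}

Put $K=16n^6$, and let $p$ be the smallest prime larger than $n^2K^{10}$. By Bertrand's postulate, $p=n^{O(1)}$. We do not try to keep the exponent small.

\begin{definition}
For $a\in[0,p-1]$, let $h_a(e_j)=a^j\bmod p$, and let $\cH=\{h_0,\dots,h_{p-1}\}$. The \emph{concatenation} of a weight function $w$ with $h\in\cH$ is $w\circ h=np\cdot w+h$.
\end{definition}

Since $0\le h(M)<np$ for every matching $M$, concatenation only breaks ties:

\begin{fact}\label{fact:refine}
Every $(w\circ h)$-optimal matching is $w$-optimal. Consequently, every $w$-tight set is $(w\circ h)$-tight.\qed
\end{fact}

We say that $w$ \emph{separates} a set $\cZ$ of vectors if the map $z\mapsto\ab{w,z}$ is injective on $\cZ$. The following is the usual hashing step, as in~\cite{FKS84,KS01}.

\begin{lemma}\label{lem:hash}
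For every weight function $w$ and every $\cZ\subseteq\{-1,0,1\}^E$ with $|\cZ|\le K^5$, there is $h\in\cH$ such that $w\circ h$ separates $\cZ$.
\end{lemma}

\begin{proof}
For distinct $z,z'\in\cZ$ we have
\[
\ab{w\circ h_a,\,z-z'}\equiv\sum_{j:\ e_j\in E}(z-z')_{e_j}\,a^j\pmod p.
\]
As $p>2$, the right-hand side is a nonzero polynomial in $a$ over $\mathbb{F}_p$, of degree at most $m$. So the pairs $z,z'$ together rule out at most $mK^{10}<p$ values of $a$.
\end{proof}

\section{Parsed cycles and their pieces}\label{sec:pieces}

We first describe the trees along which cycles will be cut.

\begin{definition}
A \emph{parse tree} on $[k]$ is a laminar family $\cT$ of nonempty intervals of $[k]$ such that $[k]\in\cT$ and every member of size at least two is the disjoint union of two members, its \emph{children}. A \emph{piece} of $\cT$ is a set $X\setminus Y$, where $X\in\cT$, $Y\in\cT\cup\{\emptyset\}$ and $Y\subseteq X$.
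\end{definition}

In particular, the empty set and all members of $\cT$ are pieces.

\begin{definition}\label{def:parsed}
A \emph{parsed cycle} of a weight-laminar pair $(w,\cL)$ consists of
\begin{itemize}
\item a cycle $C=(v_1,\dots,v_k)$ whose edge set is $M\triangle M'$ for two $w$-optimal matchings $M,M'$;
\item a parse tree $\cT$ on $[k]$ that contains the \emph{trace} $\{i:v_i\in S\}$ of every $S\in\cL$ that meets $C$.
\end{itemize}
Write $f_i=v_iv_{i+1}$, with indices modulo the even number $k$. The \emph{vector} of a set $P\subseteq[k]$ is
\[
z_P=\sum_{i\in P}(-1)^i\,\one_{f_i}\ \in\ \{-1,0,1\}^E.
\]
Let $\cZ_\lambda(w,\cL)$ consist of $0$ and the vectors of all pieces of size at most $\lambda$, over all parsed cycles of $(w,\cL)$.
\end{definition}

Note that $\cZ_\lambda(w,\cL)$ is a set of vectors. One vector may arise from many cycles and trees, and it is counted once.

\begin{lemma}\label{lem:exists}
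If $(w,\cL)$ is a weight-laminar pair and $w$ is not isolating, then $(w,\cL)$ has a parsed cycle.
\end{lemma}

\begin{proof}
Take distinct $w$-optimal matchings $M,M''$ and a cycle $C$ of $M\triangle M''$. The perfect matchings $M\triangle C$ and $M''\triangle C$ have the same total weight as $M$ and $M''$, so both are optimal. Thus $C=M\triangle M'$ for the optimal matching $M'=M\triangle C$.

Every $S\in\cL$ is tight, so $C$ has at most two edges in $\delta(S)$. Hence $S\cap V(C)$ is empty, or all of $V(C)$, or a proper arc of consecutive vertices. Choose a maximal one among these proper arcs (the singletons show that there is one). Number the vertices of $C$ so that it is $\{v_1,\dots,v_d\}$, with $d<k$. None of the proper arcs contains both $v_k$ and $v_1$, since by laminarity it would strictly contain the chosen one. So the nonempty traces form a laminar family of intervals of $[k]$.

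Extend this family to a maximal laminar family $\cT$ of nonempty intervals. It contains $[k]$ and all singletons. If $X\in\cT$ and $|X|\ge2$, then the maximal members strictly inside $X$ partition $X$. There are exactly two of them, or else the union of two adjacent ones could be added to $\cT$. So $\cT$ is a parse tree.
\end{proof}

\section{Small pieces and $\lambda$-goodness}\label{sec:good}

Our measure of progress is the size up to which pieces can be told apart by their weights.

\begin{definition}
Let $\lambda\ge1$ be an integer. A weight-laminar pair $(w,\cL)$ is \emph{$\lambda$-good} if $w$ separates $\cZ_\lambda(w,\cL)$.
\end{definition}

The induction has a start, a doubling step and an end. For the start, the vector of a piece of size one has the form $\pm\one_e$, which gives:

\begin{fact}\label{fact:start}
Let $w_0(e_j)=j$. Every weight-laminar pair $(w_0,\cL_0)$ is $1$-good.\qed
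\end{fact}

The doubling step is proved in Section~\ref{sec:key}.

\begin{theorem}\label{thm:key}
If $(w,\cL)$ is $\lambda$-good, then there are $h\in\cH$ and $\cL'\supseteq\cL$ such that $(w\circ h,\cL')$ is a $2\lambda$-good weight-laminar pair.
\end{theorem}

The induction ends when a whole cycle counts as a small piece.

\begin{lemma}\label{lem:end}
If $(w,\cL)$ is $\lambda$-good and $\lambda\ge n$, then $w$ is isolating.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:exists} gives a parsed cycle, of some length $k\le n$. The piece $[k]$ has the nonzero vector $z_{[k]}=\pm(\one_M-\one_{M'})$, where $M$ and $M'$ are both optimal. So $\ab{w,z_{[k]}}=0=\ab{w,0}$, and $w$ does not separate $\cZ_\lambda(w,\cL)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=\lceil\log_2n\rceil$. The family consists of the functions
\[
(\cdots((w_0\circ h_{a_1})\circ h_{a_2})\cdots)\circ h_{a_\ell}\ :\quad
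e_j\ \longmapsto\ (np)^\ell j+\sum_{t=1}^{\ell}(np)^{\ell-t}\,(a_t^{\,j}\bmod p),
\]
for all $a_1,\dots,a_\ell\in[0,p-1]$. By Fact~\ref{fact:start} and $\ell$ applications of Theorem~\ref{thm:key}, one of them belongs to a $2^\ell$-good pair. By Lemma~\ref{lem:end}, that function is isolating.

The family depends only on $n$. It has $p^\ell=n^{O(\log n)}$ members, and their values are less than $(np)^{\ell+1}=n^{O(\log n)}$. The prime $p$ and the residues $a^j\bmod p$ can be computed in logarithmic space. The displayed formula involves only $O(\log^2n)$-bit integers, and can be evaluated for all $j,a_1,\dots,a_\ell$ in parallel. So the construction is in $\qnc$.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}: the doubling step}\label{sec:key}

We need two properties of pieces: they have few weights, and they split into a few smaller pieces.

\subsection{Pieces have few weights}

\begin{lemma}\label{lem:few}
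For every weight-laminar pair $(w,\cL)$ and every $\lambda$, the map $z\mapsto\ab{w,z}$ takes at most $K$ values on $\cZ_\lambda(w,\cL)$.
\end{lemma}

\begin{proof}
Fix numbers $y_S$ as in Lemma~\ref{lem:dual}, and for $u,v\in V$ put
\[
\pi(u,v)=\sum_{S\in\cL:\ u\in S,\ v\notin S}y_S.
\]
Consider any parsed cycle, in the notation of Definition~\ref{def:parsed}, and any $X=[a,b]\in\cT$. Let $x=\sum_{i=a}^{b-1}(-1)^i\one_{f_i}$ be the alternating vector of the path $v_a,\dots,v_b$. We claim that for every $S\in\cL$,
\begin{equation}\label{eq:cut}
\ab{\one_{\delta(S)},x}=
\begin{cases}
(-1)^a&\text{if }v_a\in S\text{ and }v_b\notin S,\\
-(-1)^b&\text{if }v_a\notin S\text{ and }v_b\in S,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
If the trace of $S$ contains $X$ or is disjoint from $X$, both sides are zero. Otherwise, since $\cT$ is laminar, the trace is an interval $[c,d]\subsetneq X$. The edges of $C$ in $\delta(S)$ are then $f_{c-1}$ and $f_d$. As $S$ is tight, one of them is in $M$ and the other is in $M'$. The edges of $C$ alternate between $M$ and $M'$, so $c\equiv d\pmod2$. There are three cases.
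\begin{itemize}
\item If $a<c$ and $d<b$, then $v_a,v_b\notin S$. Both edges lie on the path, and their signs cancel.
\item If $a=c$ and $d<b$, then $v_a\in S$ and $v_b\notin S$. Only $f_d$ lies on the path, and its sign is $(-1)^d=(-1)^a$.
\item If $a<c$ and $d=b$, then $v_a\notin S$ and $v_b\in S$. Only $f_{c-1}$ lies on the path, and its sign is $(-1)^{c-1}=-(-1)^b$.
\end{itemize}
This proves~\eqref{eq:cut}.

All edges of $C$ are in $E_w$, so multiplying~\eqref{eq:cut} by $y_S$ and summing over $S\in\cL$ gives $\ab{w,x}$. Adding the term for $f_b$, we get
\[
\ab{w,z_X}=(-1)^a\pi(v_a,v_b)-(-1)^b\pi(v_b,v_a)+(-1)^bw(v_bv_{b+1}).
\]
The function $\pi$ does not depend on the parsed cycle. So this number is determined by the vertices $v_a,v_b,v_{b+1}$ and the parities of $a$ and $b$. Together with $\ab{w,z_\emptyset}=0$, this leaves at most $4n^2(n-1)+1\le4n^3$ possible values. The weight of a piece $X\setminus Y$ is $\ab{w,z_X}-\ab{w,z_Y}$, a difference of two such values. Hence there are at most $(4n^3)^2=K$ weights, including~$0$.
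\end{proof}

\subsection{Splitting a piece}

\begin{lemma}\label{lem:split}
Let $\lambda\ge1$ be an integer. In a parse tree $\cT$, every piece of size at most $2\lambda$ is a disjoint union of at most five pieces of size at most $\lambda$.
\end{lemma}

\begin{proof}
Let $X\setminus Y$ be the piece. We may assume that its size exceeds $\lambda$. Choose a minimal $N\in\cT$ with $Y\subseteq N\subseteq X$ and $|N\setminus Y|>\lambda$. Then $|N|\ge2$ and $N\ne Y$, so $N$ has children $N_1,N_2$, and one of them, say $N_1$, contains $Y$. This gives a partition into pieces
\[
X\setminus Y=(X\setminus N)\ \cup\ (N_1\setminus Y)\ \cup\ N_2 .
\]
The first has size less than $2\lambda-\lambda=\lambda$. The second has size at most $\lambda$, by the minimality of $N$.

If $Y=\emptyset$, minimality also gives $|N_2|\le\lambda$, so three pieces suffice. For general $Y$, apply this special case to $N_2=N_2\setminus\emptyset$, which has size at most $2\lambda$. We obtain at most $2+3$ pieces.
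\end{proof}

\subsection{One more weight function}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
By assumption $w$ separates $\cZ_\lambda(w,\cL)$, so Lemma~\ref{lem:few} gives $|\cZ_\lambda(w,\cL)|\le K$. The vector of a disjoint union is the sum of the vectors of its parts. So by Lemma~\ref{lem:split}, every vector of $\cZ_{2\lambda}(w,\cL)$ is a sum of five vectors of $\cZ_\lambda(w,\cL)$, some of which may be zero. Therefore
\[
|\cZ_{2\lambda}(w,\cL)|\le K^5 .
\]
By Lemma~\ref{lem:hash}, there is $h\in\cH$ such that $w'=w\circ h$ separates $\cZ_{2\lambda}(w,\cL)$.

By Fact~\ref{fact:refine} the sets of $\cL$ are $w'$-tight, so $\cL$ extends to a maximal laminar family $\cL'$ of $w'$-tight sets. Every parsed cycle of $(w',\cL')$ is also a parsed cycle of $(w,\cL)$: its two matchings are $w$-optimal, and its tree contains the nonempty traces of $\cL\subseteq\cL'$. Hence $\cZ_{2\lambda}(w',\cL')\subseteq\cZ_{2\lambda}(w,\cL)$, and $w'$ separates this subset too.
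\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:dual}}\label{app:dual}

Edmonds' theorem~\cite{Edm65} states that the convex hull of the indicator vectors of the perfect matchings of $G$ is
\[
\{x\in\mathbb{R}^E_{\ge0}:\ \ab{\one_{\delta(S)},x}=1\text{ if }|S|=1,\quad \ab{\one_{\delta(S)},x}\ge1\text{ if }|S|\ge3\text{ is odd}\}.
\]
Minimize $\ab{w,x}$ over this polytope, and fix an optimal dual solution. It satisfies complementary slackness with every $w$-optimal matching. So it is supported on $w$-tight sets, and the dual constraint of every edge of $E_w$ holds with equality. Writing $d_S$ for the restriction of $\one_{\delta(S)}$ to $E_w$, this says that the restriction of $w$ to $E_w$ is a linear combination of the vectors $d_T$ with $T$ tight.

It remains to show that each such $d_T$ lies in the span of $\{d_S:S\in\cL\}$. We use induction on the number of members of $\cL$ that cross $T$. If there are none, then $T\in\cL$ by maximality. Otherwise let $S\in\cL$ cross $T$, and define two odd sets by
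\[
(A,B)=
\begin{cases}
(S\cap T,\ S\cup T)&\text{if }|S\cap T|\text{ is odd},\\
(S\setminus T,\ T\setminus S)&\text{if }|S\cap T|\text{ is even}.
\end{cases}
\]
In both cases $\one_{\delta(A)}+\one_{\delta(B)}\le\one_{\delta(S)}+\one_{\delta(T)}$ holds on every edge. Sum this over a $w$-optimal matching. The right-hand side gives $2$. Each term on the left gives at least $1$, because $A$ and $B$ are odd. So equality holds throughout. Thus $A$ and $B$ are tight, and $d_T=d_A+d_B-d_S$.

To apply the induction hypothesis to $A$ and $B$, note first that $S$ crosses neither of them. Next, let $R\in\cL$ be a set that does not cross $T$; it does not cross $S$ either. If $R$ contains one of $S,T$, then it contains both, since $S$ and $T$ cross, and so it contains $A$ and $B$. Otherwise $R$ is contained in or disjoint from each of $S$ and $T$, and hence also each of $A$ and $B$. In both cases $R$ crosses neither $A$ nor $B$. So each of $A,B$ crosses fewer members of $\cL$ than $T$ does, which completes the induction.\qed

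\end{document}
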